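\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\val}{{\rm val}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\wt}[1]{\overline{#1}}
\newcommand{\s}{\mathbf s}
\newcommand{\WW}{\mathcal W}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Gelfand--Graev coefficients and class groups]{Metaplectic Gelfand--Graev coefficients and torsion in class groups}
\author{Claude}
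\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$ be odd and let $F$ be a number field containing the $n$-th roots of unity. We construct one automorphic form on the $n$-fold cover of $\SO(2n+1)$ whose subregular Gelfand--Graev coefficients are the orders of the $n$-torsion in the relative class groups of all quadratic extensions of $F$.

The form is a residue of the Eisenstein series induced from the theta representation of $\GL(n)$. The main step is a closed formula for the unramified Bessel integral of this Eisenstein series, valid also where the quadratic extension ramifies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper follows a chain of three objects, leading from the local theory of covering groups to arithmetic:
\begin{equation}\label{chain}
\Theta\ \rightsquigarrow\ \Phi\ \rightsquigarrow\ \Cl(E)[n].
\end{equation}
Here $n=2k+1\geq 3$ is odd, $F$ is a number field containing $\mu_n$, and
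\begin{enumerate}
\item[(i)] $\Theta$ is the theta representation of Savin's $n$-fold cover of $\GL_n$. At a tame place its Whittaker space is a line, because the symmetric group has exactly one free orbit on $(\Z/n\Z)^n$;
\item[(ii)] $\Phi$ is a residue of the Eisenstein series on the $n$-fold cover of $\SO_{2n+1}$ induced from $\Theta$;
\item[(iii)] $E$ runs over the quadratic extensions of $F$, and $\Cl(E)[n]$ is the $n$-torsion in the class group.
\end{enumerate}

The work of Gao--Gurevich--Karasiewicz \cite{GGK25,GGK26}, recently extended by Buciumas \cite{Buc}, describes the local Whittaker spaces of covers through Hecke algebras and quantum groups. The global question behind this theory goes back to Kubota and Kazhdan--Patterson \cite{KP}: which numbers are the Fourier coefficients of automorphic forms on an $n$-fold cover? Hecke eigenvalues do not determine them, and few answers are known; see the introduction of \cite{KOW}. Gauss sums occur for certain theta functions \cite{Pa77,KP}. On double covers one finds class numbers of quadratic fields \cite{Zag}, and Leslie--Pollack \cite{LP} found a form on the double cover of $G_2$ whose coefficients see the $2$-torsion in narrow class groups of cubic fields. The last result is the closest antecedent of ours.

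We show that, for every odd $n$, the $n$-fold covers see the $n$-torsion of class groups. We know of no earlier realization of such torsion by Fourier coefficients for any prime $n\geq 5$.

To state the result, let $V$ be the quadratic space with basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$, where $(e_i,e_{-i})=1$ for $i\ne0$, $(e_0,e_0)=2$, and all other products vanish. Put $G=\SO(V)$, and let $\wt G$ be the pull-back of Matsumoto's $n$-fold cover of ${\rm SL}(V)$. Set
$$X_i=\langle e_1,\dots,e_i\rangle,\qquad X=X_{n-1},\qquad V_0=\langle e_n,e_0,e_{-n}\rangle .$$
Let $U$ be the unipotent radical of the stabilizer of $X_1\subset\dots\subset X_{n-1}$. Fix a nontrivial character $\psi$ of $F\backslash\A$. Each $\xi\in V_0$ gives a character
$$\psi_\xi(u)=\psi\Big(\sum_{i=1}^{n-2}(ue_{i+1},e_{-i})+(u\xi,e_{-(n-1)})\Big)$$
of $U$. For anisotropic $\xi$ this is the Gelfand--Graev, or Bessel, character of the subregular orbit $(2n-1,1,1)$. We write $\xi_m=e_n+me_{-n}$ and $\psi_m=\psi_{\xi_m}$. For an automorphic form $\Phi$ on $\wt G(\A)$ put
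$$\Phi_m(g)=\int_{U(F)\backslash U(\A)}\Phi(ug)\,\psi_m(u)^{-1}\,du .$$

Let $S$ be a large finite set of places, specified in \S\ref{SS:theta}. The ring $O_S$ of $S$-integers is principal, so every quadratic extension of $F$ is $F(\sqrt m)$ for a squarefree $m\in O_S$. Fix a set $\mathcal M$ of representatives for the finite group $F_S^\times/F_S^{\times 2n}$, and write
$$m=m_0\lambda^{2n},\qquad m_0\in\mathcal M,\quad \lambda\in F_S^\times .$$
Let $g_m\in\wt G(F_S)$ be the $n$-th power of any lift of the scalar $\lambda^{-1}\in\GL(X_n)\subset G$. Conjugation by $g_m$ carries $\psi_m$ to $\psi_{m_0}$ on $U(F_S)$. Thus evaluating $\Phi_m$ at $g_m$ removes the variation of the local Bessel function at $S$. The modulus of $g_m$ on $U(F_S)$ satisfies $\delta_U(g_m)^{1/2}=|m/m_0|_S^{(1-n^2)/4}$.

\begin{thm}[Theorem \ref{T:gen} and Corollary \ref{C:class}]\label{T:M1}
There is a genuine smooth automorphic form $\Phi$ on $\wt G(\A)$, unramified outside $S$, such that
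$$\Phi_m(g_m)=\delta_U(g_m)^{1/2}\cdot\frac{|\Cl(F(\sqrt m))[n]|}{|\Cl(F)[n]|}$$
for every squarefree $m\in O_S$ which is not a square in $F$. The form $\Phi$ is the residue at $s=1$ of an Eisenstein series induced from $\Theta$.
\end{thm}

The unfolding of the Eisenstein series in \S\ref{S:Eis} is the familiar one for linear groups; see \cite{Sou,BFF,JZ}. The use of $\Theta$ to obtain Euler products on covers appears in \cite{BF,Kap}. The unfolding leads to a function $b(t,s)$ on the stabilizer $T_m$ of $\xi_m$ in $\SO(V_0)$, which is the norm-one torus of $F(\sqrt m)$. Our second result evaluates this function. Here $\ell(t)\in\Z_{\geq0}$ is the length of $t$ in the cyclic group $T_m(F_v)/T_m(O_v)$.

\begin{thm}[Theorem \ref{T:loc} and Proposition \ref{P:kappa}]\label{T:M2}
Let $v\notin S$, and let $m$ be as above. Then $b(\cdot,s)$ is supported on $T_m(O_v)\,T_m(F_v)^n$, and
$$b(t_0t^n,s)=q_v^{-s\ell(t)}\prod_{j=1}^{k}\big(1-q_v^{-2s-2j}\big)\qquad(t_0\in T_m(O_v),\ t\in T_m(F_v)).$$
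\end{thm}

We prove this in \S\ref{S:loc} without expanding the integral. A lattice argument shows that it is a polynomial and bounds its degree. The wavefront set theorem of Karasiewicz--Okada--Wang \cite{KOW} then supplies as many zeros as the degree allows. One constant remains when $F(\sqrt m)$ ramifies at $v$, and we determine it globally.

By Theorem \ref{T:M2}, the coefficient of the Eisenstein series is an Epstein zeta function in which only $n$-th powers of ideals occur. Its residue counts ideal classes whose $n$-th power is trivial. This is carried out in \S\ref{S:class}, and gives the second arrow in \eqref{chain}. In \S\ref{S:rmk} we comment on the scope of the result.

\section{The theta representation and an Eisenstein series}\label{S:Eis}

\subsection{Splittings}
The cover $\wt G$ is the Brylinski--Deligne cover \cite{BD} whose quadratic form on the cocharacter lattice $\Z^n$ is $\sum y_i^2$. Genuine representations are taken with respect to a fixed embedding $\mu_n\subset\C^\times$. The cover splits over $G(F)$, and canonically over unipotent subgroups. If $v$ lies over $p\nmid 2n$, it splits uniquely over $K_v=G(O_v)$ and over each pro-$p$ subgroup. We use these splittings without comment.

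For a commutative subgroup $A$ and $t\in A$, put
$$z(t)=\bar t^{\,n},$$
where $\bar t$ is any lift of $t$. Commutators in $\wt A$ are bimultiplicative with values in $\mu_n$, and $n$ divides $n(n-1)/2$. Hence $z$ is a homomorphism from $A$ to the center of $\wt A$.

Let $\varrho\in G(F)$ negate $e_{\pm n}$ and fix the other basis vectors. It acts on $T_m$ by inversion. As $n$ is odd, every local or adelic point $t$ of $T_m$ has a unique lift $\s(t)$ with
$$\varrho\,\s(t)\,\varrho^{-1}=\s(t)^{-1}.$$
Since $\varrho$ lies in $G(F)$ and in $K_v$, uniqueness gives the following.

\begin{lm}\label{L:sec}
The section $\s$ agrees with the splitting of $G(F)$ on $T_m(F)$, and with that of $K_v$ on $T_m(O_v):=T_m(F_v)\cap K_v$ for $v\nmid 2n$. The adelic section is the product of the local ones, and $\s(t_1t^n)=\s(t_1)z(t)$.
\end{lm}

\subsection{Theta representations}\label{SS:theta}
Let $Y_0=\langle e_{-1},\dots,e_{-n}\rangle$, and let $P=MU_P$ be its stabilizer, with $M=\GL(X_n)=\GL_n$. Thus $\delta_P=|\det|^{-n}$. The cover $\wt M$ is Savin's cover, of type (C1) in \cite{GGK25}. The commutator of $\diag(a_i)$ and $\diag(a_i')$ in it is $\prod_i(a_i,a_i')_n^{2}$.

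For $\nu\in\C^n$, let $I(\nu)$ be the normalized genuine principal series of $\wt G$, induced from the upper Borel subgroup with central character
$$z(\diag(t_i))\mapsto\prod|t_i|^{\nu_i}.$$
We use the same notation for $\wt M$ and for the covers of the groups $\SO_{2r+1}\subset G$. In these coordinates the Gindikin--Karpelevich factor of a root $\alpha$ is
\begin{equation}\label{GK}
\zeta_v(\langle\nu,\alpha^\vee\rangle)/\zeta_v(1+\langle\nu,\alpha^\vee\rangle);
\end{equation}
see \cite{Mc,Gao}. The local theta representation is the irreducible subrepresentation of $I(-\rho)$. For $\wt M$ we call it $\Theta_v$; here $-\rho=(-k,\dots,k)$. We need three known facts.

\begin{enumerate}
\item[(T1)] For $v\nmid 2n\infty$, the representation $\Theta_v$ is spherical, and its Iwahori-fixed vectors form a line $\C\theta_v$. Its normalized Jacquet module is irreducible with parameter $-\rho$ \cite[\S I.2]{KP}.
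\item[(T2)] For such $v$, the space of Whittaker functionals on $\Theta_v$ is one-dimensional (\cite[\S I.3]{KP}, \cite[Theorem 8.8]{GGK26}).
\item[(T3)] The representation $\Theta=\otimes_v\Theta_v$ is realized by residues of Borel Eisenstein series on $\wt M(\A)$, and its global Whittaker functional $\WW$ is nonzero (\cite[\S\S II.1--II.2]{KP}; see \cite{Kap} for this cover).
\end{enumerate}

Note that, up to an automorphism of $\mu_n$, our $\wt M$ is the Kazhdan--Patterson cover with twisting parameter $c=k$.

We let $S$ consist of the archimedean places and all places over a finite set of rational primes. We take this set so large that $O_S$ is principal and the following hold for $v\notin S$:
\begin{itemize}
\item $v\nmid 2n$, the field $F_v$ is unramified over $\Q_p$, and $\psi_v$ has conductor $O_v$;
\item $p$ exceeds the bound in \cite[Theorem 1.1]{KOW} for each $\SO_{2r+1}$ with $r\leq n$.
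\end{itemize}
We also require $\WW(\theta_S\otimes\bigotimes_{v\notin S}\theta_v)=1$ for some $\theta_S\in\Theta_S$. By (T2) we then have $\WW=\WW_S\otimes\bigotimes_{v\notin S}\WW_v$, with $\WW_S(\theta_S)=\WW_v(\theta_v)=1$.

\subsection{Orbits of $U$}
We identify $P\backslash G$ with the variety of isotropic $n$-planes by $g\mapsto g^{-1}Y_0$. We have $U=U_MU'$, where $U_M=U\cap P$ is the upper unipotent subgroup of $M$, and $U'$ is generated by the root subgroups of $\epsilon_i+\epsilon_j$ $(i<j\leq n)$ and $\epsilon_i$ $(i<n)$. On $U_M$, every $\psi_m$ is the standard Whittaker character.

Let $\Omega$ be the open set of planes $Y$ with $Y\cap X=0$. For $Y\in\Omega$, the line $Y\cap X^\perp$ maps to an isotropic line in $X^\perp/X=V_0$. The fiber of this map over $\langle e_{-n}\rangle$ is the free orbit $U'Y_0$. Thus the $U$-orbits in $\Omega$ correspond to the isotropic lines of $V_0$. The torus $T_m$ has a free open orbit on these lines, containing $\langle e_{-n}\rangle$. If $m$ is not a square, $T_m(F)$ is simply transitive on the rational lines.

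The other orbits are handled by the next lemma. We will also use it over a residue field.

\begin{lm}\label{L:lin}
In a nondegenerate quadratic space of characteristic not $2$, let $x_1,\dots,x_{n-1}$ be a basis of an isotropic subspace $X'$, and let $x_n$ be anisotropic and orthogonal to $X'$. Let $Y$ be an isotropic subspace with $Y\cap X'\neq0$. Then there exist $i<n$, $y\in Y\cap(x_i+\langle x_1,\dots,x_{i-1}\rangle)$ and $w\in Y^\perp$ such that
$$(w,x_1)=\dots=(w,x_i)=0,\qquad (w,x_{i+1})=1.$$
\end{lm}
\begin{proof}
Take the largest $i<n$ for which such a $y$ exists. The vector $w$ exists unless $x_{i+1}\in Y+\langle x_1,\dots,x_i\rangle$. For $i<n-1$ this is excluded by maximality. For $i=n-1$ it is excluded because every vector of $x_n+X'$ is anisotropic.
\end{proof}

For an isotropic vector $y$ and $w\perp y$, consider the Eichler transformation
$$u(y,w):\ x\mapsto x+(x,w)y-(x,y)w-\tfrac12(w,w)(x,y)y .$$
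If $y\in Y$ and $w\in Y^\perp$, it lies in the unipotent radical of the stabilizer of $Y$. If $y\in X_i$ and $w\in X_i^\perp$ with $i<n$, it lies in $U$, and
\begin{equation}\label{eich}
\psi_\xi(u(y,w))=\psi\big((y,e_{-i})(w,e_{i+1})\big),
\end{equation}
where $e_{i+1}$ is to be replaced by $\xi$ when $i=n-1$.

\subsection{The Eisenstein series}
Put $\sigma=(s-\frac12)/n$ and, locally or globally,
$$\II(s)={\rm Ind}_{\wt P}^{\wt G}\big(\Theta\otimes|\det|^{-\sigma}\big).$$
Conjugating by the longest Weyl element gives an embedding
\begin{equation}\label{emb}
\II(s)\subset I(\nu_s),\qquad \nu_s=(s-\tfrac12-k,\ \dots,\ s-\tfrac12+k).
\end{equation}
Let $\EE(g,f_s)$ be the Eisenstein series of a holomorphic section $f_s$. It converges for ${\rm Re}(s)\gg0$ and continues meromorphically \cite{MW95}. We allow sections that are smooth but not $K$-finite at infinity \cite{Lap,Wal}. This is legitimate on the cover: all archimedean places are complex, so at a fixed finite level we are dealing with arithmetic quotients of $G(F_\infty)$.

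For a $(U_M,\psi_\xi)$-equivariant functional $\WW'$ on $\Theta$, define
$$J_{\WW',\xi}(f)=\int_{U_M\backslash U}\WW'(f(u))\,\psi_\xi(u)^{-1}du=\int_{U'}\WW'(f(u))\,\psi_\xi(u)^{-1}du ,$$
where $U'(O_v)$ has volume $1$ for $v\notin S$. This is $(U,\psi_\xi)$-equivariant and converges for ${\rm Re}(s)\gg0$. Locally it converges for every $s$ if $f$ has compact support in $\Omega$, since $U'Y_0$ is closed in $\Omega$. We abbreviate $J_m=J_{\WW,\xi_m}$.

\begin{prop}\label{P:unf}
If $m\in F^\times$ is not a square and ${\rm Re}(s)\gg0$, then
$$\EE_m(g,f_s)=\sum_{\gamma\in T_m(F)}J_m(\gamma g\cdot f_s).$$
\end{prop}
\begin{proof}
Group the terms of $\EE$ by $U(F)$-orbits of rational planes $Y$. Suppose $Y\cap X\neq0$, and take $y,w$ from Lemma \ref{L:lin}. The term of $Y$ is left invariant under $\{u(y,cw):c\in\A\}$, on which $\psi_m$ is nontrivial by \eqref{eich}. So this orbit contributes zero. The remaining orbits are represented by the $\gamma^{-1}Y_0$ with $\gamma\in T_m(F)$. Since $\gamma$ normalizes $(U,\psi_m)$, each unfolds to the stated term.
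\end{proof}

\section{The unramified Bessel integral}\label{S:loc}

In this section we fix $v\notin S$ and drop it from the notation. Thus $F$ is $p$-adic, with integers $O$, uniformizer $\varpi$ and residue field of order $q$. Let $f_0\in\II(s)$ be the $K$-fixed vector with $f_0(1)=\theta$. Fix $m$ with $\val(m)\in\{0,1\}$, write $T=T_m(F)$, and put
$$b(t,s)=J_m(\s(t)f_0),\qquad Z=q^{-\sigma},\qquad D(s)=\prod_{j=1}^k(1-q^{-2s-2j}).$$
Note that $Z^n=q^{1/2-s}$. The group $T/T(O)$ is $\Z$, trivial, or $\Z/2\Z$, according as $F[\sqrt m]$ is split, inert or ramified. Let $\ell(t)\geq0$ be the word length of $t$ in this cyclic group.

\begin{thm}\label{T:loc}
The function $b(\cdot,s)$ is supported on $T(O)T^n$, and
$$b(t_0t^n,s)=(\kappa q^{-s})^{\ell(t)}D(s)\qquad(t_0\in T(O),\ t\in T).$$
Here $\kappa=1$ if $m$ is a unit. If $\val(m)=1$, then $\kappa\in\C$ depends on $m$ only through its square class.
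\end{thm}

\subsection{The Whittaker function of $\Theta$}
Write $a(\alpha)=\diag(1,\dots,1,\alpha)\in M$. It also lies in $\SO(V_0)$.

\begin{lm}\label{L:W}
\begin{enumerate}
\item[(i)] The scalars in $M(O)$ preserve $\WW$. For $\bar g\in\wt M$ one has $\WW(\Theta(\bar g)\theta)=0$ unless $n$ divides $\val(\det g)$.
\item[(ii)] If $|\alpha|\geq1$, then $\WW(\Theta(z(a(\alpha)))\theta)=|\alpha|^{k-nk}$.
\end{enumerate}
\end{lm}
\begin{proof}
By (T2), a scalar $\varepsilon\in O^\times$ multiplies $\WW$ by a constant. It fixes $\theta$, so the constant is $1$. Its commutator with $\bar g$ is $(\varepsilon,\det g)_n^{2}$, and (i) follows.

For (ii), average $\Theta(z(a(\alpha)))\theta$ over $U_M(O)$. This does not change the value of $\WW$. Since $z(a(\alpha))$ is dominant and central in the covering torus, the average is Iwahori-fixed, hence a multiple of $\theta$. Projecting to the Jacquet module and using (T1), we find that the multiple is $|\alpha^n|^{-k}|\alpha|^{k}$.
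\end{proof}

\subsection{A bound for the degree}
Call $\xi\in V_0(O)$ \emph{admissible} if $(\xi,e_{-n})\neq0$ and one of the following holds:
\begin{itemize}
\item $(\xi,\xi)$ is a unit, in which case we put $\delta=0$;
\item $\xi=ce_n+c'e_{-n}$ with $\val(cc')=1$, in which case we put $\delta=1$.
\end{itemize}
Fix such a $\xi$, and put $h=\val(\xi,e_{-n})$. Let $\bar a$ lift $a((\xi,e_{-n})^{-1})$, and write $J=J_{\WW\circ\Theta(\bar a),\,\xi}$.

Let $\omega=e_{-1}\wedge\dots\wedge e_{-n}$, and let $q^{l(g)}$ be the largest absolute value of a coordinate of $g^{-1}\omega$ in the standard basis. If $g\in U_P\,g_M\,K$ with $g_M\in M$, then $q^{l(g)}=|\det g_M|$. So $f_0(g)$ is $Z^{l(g)}$ times a vector independent of $s$. For $u\in U$ we have $l(u)\geq0$, and for $u\in U'$ equality holds exactly when $u\in U'(O)$.

The next proof adapts the averaging argument of Rodier and Casselman--Shalika \cite{Rod,CS} to a Moy--Prasad subgroup \cite{MP}.

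\begin{lm}\label{L:deg}
There is a compact open subgroup $\Lambda\subset U$, independent of $s$, such that
$$f_1=\vol(\Lambda)^{-1}\int_\Lambda\psi_\xi(u)^{-1}\,uf_0\,du$$
has compact support in $\Omega$, and $J(f_1)$ is a polynomial in $Z$ of degree at most $n(n-1)+n\delta$.
\end{lm}
\begin{proof}
\emph{Step 1: a norm adapted to $\psi_\xi$.} Put
$$\lambda_i=n-i+\delta/2\quad(1\leq i<n),\qquad \lambda_n=\delta(\tfrac12-h),\qquad\lambda_0=0,\qquad\lambda_{-i}=-\lambda_i ,$$
and $\|\sum c_ie_i\|=\max|c_i|q^{-\lambda_i}$. Then $|(x,y)|\leq\|x\|\|y\|$ and $\|\xi\|^2=|(\xi,\xi)|=q^{-\delta}$. The vectors $\varpi^{i-n}e_i$ with $i<n$ have the same norm as $\xi$.

Let $\Lambda$ be the stabilizer of the norm in $U$. Let $G^+$ be the group of $g\in G$ with $\|gx-x\|<\|x\|$ for all $x\neq0$. It is normalized by $\Lambda$, and $\Lambda G^+$ is pro-$p$. We have $\|e_{i+1}\|\|e_{-i}\|=q$ for $i\leq n-2$, and $\|\xi\|\|e_{-(n-1)}\|=q$. Hence $\psi_\xi$ is trivial on $U\cap G^+$, and extends to a character $\chi$ of $\Lambda G^+$ trivial on $G^+$.

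Let $R^-$ be the parabolic subgroup opposite to $U$. Then $G^+=(G^+\cap U)(G^+\cap R^-)$. For $g\in G^+\cap R^-$, the nonzero entries of $g-1$ have absolute value less than $q^{\lambda_i-\lambda_j}\leq q$. Thus $G^+\cap R^-\subset K$. It follows that $\Lambda G^+$ acts on $f_1$ by $\chi$.

\emph{Step 2: the support of $f_1$.} Let $\LL$ and $\LL^+$ be the closed and open balls of radius $\|\xi\|$. The form $(x,y)/(\xi,\xi)$ makes $\mathsf V=\LL/\LL^+$ a nondegenerate quadratic space of dimension $2n+1-\delta$ over the residue field. For an isotropic $n$-plane $Y$, let $\mathsf Y$ be the image of $Y\cap\LL$. Define $\mathsf X_i$ and $\mathsf X$ likewise.

Every nonzero isotropic vector has norm in $\|\xi\|q^\Z$: otherwise $\delta=1$ and its $e_0$-component strictly dominates, which is impossible. Hence $\dim\mathsf Y=n$. Moreover $Y^\perp\cap\LL$ maps onto $\mathsf Y^\perp$. For $\delta=0$ this holds because $\LL$ is unimodular, and for $\delta=1$ because $\mathsf Y^\perp=\mathsf Y$.

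We claim that $f_1(g)=0$ if $Y=g^{-1}Y_0$ satisfies $\mathsf Y\cap\mathsf X\neq0$. Apply Lemma \ref{L:lin} in $\mathsf V$, taking for $x_i$ the image of $\varpi^{i-n}e_i$ $(i<n)$ and for $x_n$ the image of $\xi$. Lift the resulting pair of vectors to $\LL$ in two ways:
$$(y,w)\in Y\times Y^\perp,\qquad (y',w')\in X_i\times X_i^\perp .$$
For $c\in O$ put $u_c=u(y,cw/(\xi,\xi))$ and $u_c'=u(y',cw'/(\xi,\xi))$. Both preserve the norm, and they act in the same way on $\mathsf V$. When $\delta=1$ both act trivially on the remaining graded line, being unipotent. Hence $u_c\in u_c'G^+$, and \eqref{eich} gives
$$\chi(u_c)=\psi_\xi(u'_c)=\psi(c/\varpi).$$
On the other hand $gu_cg^{-1}\in U_P$, so $f_1(gu_c)=f_1(g)$. This proves the claim. The planes with $\mathsf Y\cap\mathsf X=0$ form a compact subset of $\Omega$, independent of $s$.

\emph{Step 3: the degree.} Let $u\in U'$, and suppose that $Y=u^{-1}Y_0$ has $\mathsf Y\cap\mathsf X=0$. Then the projection $Y\to Y_0$ along $X_n\oplus Fe_0$ is an isometry. Indeed, otherwise $\mathsf Y$ contains a nonzero vector with no $Y_0$-component. Being isotropic, this vector lies in $\mathsf X_n$, and it does not lie in $\mathsf X$. But $u^{-1}e_{-n}\in e_{-n}+X$ gives a second vector of $\mathsf Y\smallsetminus\mathsf X$, and the two pair nontrivially. This is a contradiction.

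Therefore $\|u^{-1}\omega\|\leq\prod_{i=1}^n\|e_{-i}\|$, and the same bound holds for $uu_1$ with $u_1\in\Lambda$. Passing to standard coordinates gives
$$0\leq l(uu_1)\leq\sum_{i=1}^n(\lambda_i+|\lambda_i|)\leq n(n-1)+n\delta .$$
Since $J(f_1)$ is an integral of the values $f_0(uu_1)$ over a compact set of such pairs, the lemma follows.
\end{proof}

We write $\mathcal P_\xi(Z)=J(f_1)$. For ${\rm Re}(s)\gg0$ it equals $J(f_0)$.

\subsection{The zeros}
For a genuine representation $\pi$ of finite length, let $d(\pi)$ be half the largest dimension of an orbit in its wavefront set. We use two consequences of the local character expansion \cite{Li} and the M\oe glin--Waldspurger theorem for covers \cite{MW87,Pat}. First, $d(\pi)$ is the growth exponent of the dimensions of the spaces fixed by principal congruence subgroups. Second, for $\pi$ on $\wt G$,
\begin{equation}\label{MW}
\pi_{U,\psi_\xi}\neq0\quad\Longrightarrow\quad d(\pi)\geq n^2-1 .
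\end{equation}

\begin{lm}\label{L:small}
If $k+2\leq r\leq n$, the theta representation $\Theta^{(r)}$ of $\wt\SO_{2r+1}$ satisfies $d(\Theta^{(r)})\leq r^2-2$.
\end{lm}
\begin{proof}
By \cite[Theorem 1.1]{KOW}, the stable wavefront set of $\Theta^{(r)}$ is the orbit attached by the Springer correspondence to $j_{W'}^{W}({\rm sgn})$. Here $W'$ is the Weyl group of the roots $\alpha$ with $n\mid\langle\rho,\alpha^\vee\rangle$. This representation is generated by the product of the positive roots of $W'$, and does not occur in lower degree in the symmetric algebra.

The representations attached to the regular and subregular orbits of type $B_r$ are the trivial one, the reflection representation, and the standard representation of the quotient $S_r$. They first occur in degrees $0$, $1$ and $2$.

Now $\rho=(r-\frac12,\dots,\frac12)$ has coordinates $\rho_a=\frac n2$, $\rho_b=\frac n2+1$ and $\rho_c=\frac n2-1$. So $\epsilon_a$ and $\epsilon_b+\epsilon_c$ are roots of $W'$. Either the product has degree at least $3$, or it equals $\epsilon_a(\epsilon_b+\epsilon_c)$, which is not fixed by sign changes. In both cases the orbit is neither regular nor subregular.
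\end{proof}

\begin{lm}\label{L:zero}
The polynomial $\mathcal P_\xi$ vanishes at $s=-1,\dots,-k$.
\end{lm}
\begin{proof}
Let $s=-j$ and $r=k+j+1$. Then
$$\nu_s=(-r+\tfrac12,\dots,-\tfrac12,\ \tfrac12,\dots,n-r-\tfrac12).$$
Let $\nu'$ be obtained by moving the $n-r$ positive entries to the front. The principal series $I(\nu')$ has a spherical subrepresentation $\pi$, induced from the cover of $\GL_1^{n-r}\times\SO_{2r+1}$ with $\Theta^{(r)}$ on the last factor. By Lemma \ref{L:small},
$$d(\pi)=n^2-r^2+d(\Theta^{(r)})\leq n^2-2 .$$

The intertwining operator $I(\nu')\to I(\nu_s)$ involves only roots with $\langle\nu',\alpha^\vee\rangle\geq1$. It therefore converges, and by \eqref{GK} it does not kill the spherical vector. In view of \eqref{emb}, the subrepresentation $\Sigma\subset\II(s)$ generated by $f_0$ is a subquotient of $\pi$. So $\Sigma_{U,\psi_\xi}=0$ by \eqref{MW}.

Since $f_1\in\Sigma$, its average against $\psi_\xi^{-1}$ over some compact open subgroup of $U$ is zero. The functional $J$ is defined and equivariant on sections with compact support in $\Omega$. Hence $J(f_1)=0$.
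\end{proof}

\begin{prop}\label{P:poly}
If $n\mid h$, then $\mathcal P_\xi=\WW(\Theta(\bar a)\theta)\,D(s)$. If $\delta=0$ and $n\nmid h$, then $\mathcal P_\xi=0$. If $\delta=h=1$, then $\mathcal P_\xi$ is a constant multiple of $Z^{n-1}D(s)$.
\end{prop}
\begin{proof}
Expand the convergent integral $J(f_0)$ according to the value of $l(u)$. The constant term is $\WW(\Theta(\bar a)\theta)$. Only even values of $l(u)$ occur, since the spinor norm is trivial on unipotent elements, is a unit on $K$, and is $\det$ on $M$. By Lemma \ref{L:W}(i), only values $l(u)\equiv-h\pmod n$ contribute.

Let $l_0\in[0,2n)$ be even and congruent to $-h$ modulo $n$. Then $\mathcal P_\xi=Z^{l_0}\mathcal Q(Z^{2n})$ for a polynomial $\mathcal Q$. By Lemma \ref{L:deg},
$$\deg\mathcal P_\xi\leq 2nk+n\delta<2n(k+1),$$
so $\deg\mathcal Q\leq k$. As $Z^{2n}=q^{1-2s}$, Lemma \ref{L:zero} gives $k$ distinct zeros of $\mathcal Q$. Hence $\mathcal P_\xi=cZ^{l_0}D(s)$ for a constant $c$.

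If $n\mid h$, then $l_0=0$ and $c$ is the constant term. If $\delta=0$ and $l_0>0$, the degree bound forces $c=0$. If $h=1$, then $l_0=n-1$.
\end{proof}

\subsection{Proof of Theorem \ref{T:loc}}
Let $\bar p$ lift an element $p\in P\cap\SO(V_0)$ with Levi component $a(\alpha)$. It normalizes $U$ and $U_M$, and has modulus $|\alpha|^{n-1}$ on $U_M\backslash U$. A change of variables gives
\begin{equation}\label{move}
J_m(\bar pf_0)=|\alpha|^{n/2-1-\sigma}\,J_{\WW\circ\Theta(\bar p),\,p^{-1}\xi_m}(f_0).
\end{equation}
By Lemma \ref{L:sec} we have $b(t_0t^n,s)=J_m(z(t)f_0)$. Proposition \ref{P:poly} with $\xi=\xi_m$ gives $b(t_0,s)=D(s)$. This settles the inert case.

Suppose $m=\beta^2$. There are integral unipotent elements $u^-,u^+\in\SO(V_0)$, fixing $e_{-n}$ and $e_n$ respectively, with
$$u^+(\beta e_0)=e_n+\beta e_0,\qquad u^-(e_n+\beta e_0)=\xi_m .$$
Thus every $t\in T$ has the form $u^-u^+a(\alpha)(u^-u^+)^{-1}$. Changing the sign of $\beta$ exchanges the two isotropic lines in $\xi_m^\perp\cap V_0$, and so inverts $\alpha$. We may therefore assume $|\alpha|=q^{\ell(t)}\geq1$.

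Then $a(\alpha)^{-1}u^+a(\alpha)\in K$, so $\s(t)f_0=\bar pf_0$ for a lift $\bar p$ of $p=u^-a(\alpha)$. The vector $p^{-1}\xi_m=\alpha^{-1}e_n+\beta e_0$ is admissible, with $\delta=0$ and $h=\ell(t)$. By \eqref{move} and Proposition \ref{P:poly}, $b(t,s)=0$ unless $n\mid\ell(t)$.

In the same way $z(t)f_0=u^-z(a(\alpha))f_0$, with no root of unity, since $z$ commutes with conjugation. Lemma \ref{L:W}(ii) now gives
$$J_m(z(t)f_0)=|\alpha|^{n(n/2-1-\sigma)+k-nk}D(s)=|\alpha|^{-s}D(s).$$

Finally suppose $\val(m)=1$. The nontrivial class of $T/T(O)$ contains the involution
$$t_1:\quad e_n\mapsto me_{-n},\qquad e_0\mapsto-e_0,\qquad e_{-n}\mapsto m^{-1}e_n ,$$
and $t_1=t_1^n\in a(m^{-1})K$. The vector $a(m)\xi_m=me_n+e_{-n}$ is admissible with $\delta=h=1$. By \eqref{move} and Proposition \ref{P:poly}, $b(t_1,s)$ is a constant multiple of $Z^nD(s)$. We write it as $\kappa q^{-s}D(s)$. Conjugating by a scalar in $M(O)$ and using Lemma \ref{L:W}(i), we see that $\kappa$ is unchanged when $m$ is multiplied by the square of a unit. \qed

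\section{Torsion in class groups}\label{S:class}

We return to the number field $F$. In this section $m\in O_S$ is squarefree and not a square, and $E=F(\sqrt m)$. We identify $T=T_m$ with the norm-one torus of $E$. For $m=m_0\lambda^{2n}$ we identify $T(F_S)$ with $T_{m_0}(F_S)$ through conjugation by $g_m$. We fix a Haar measure on each $T_{m_0}(F_S)$, and give $T(O_v)$ volume $1$ for $v\notin S$.

\subsection{An Epstein zeta function}

\begin{prop}\label{P:eps}
Given $\phi_{m_0}\in C_c^\infty(T_{m_0}(F_S))$ for each $m_0\in\mathcal M$, there is an entire section $f_s$, spherical outside $S$, with the following property. For all $m$, all $t\in T(\A)$ and ${\rm Re}(s)\gg0$,
$$\EE_m(z(t)g_m,f_s)=\delta_U(g_m)^{1/2}\,|m/m_0|_S^{s/2}\sum_{\gamma\in T(F)}\phi_{m_0}(\gamma t_S^n)\prod_{v\notin S}b_v(\gamma t_v^n,s).$$
\end{prop}
\begin{proof}
The multiplication map $P\times U'\times T_{m_0}\to G$ is an open embedding over $F_S$. Choose $\eta\in C_c^\infty(U'(F_S))$ with $\int\eta\,\psi_{m_0}^{-1}=1$. Define a section supported in the image of this map by
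$$f^{m_0}_s(\bar p\,u\,\s(t))=\delta_P(p)^{1/2}|\det p|^{-\sigma}\,\eta(u)\,\phi_{m_0}(t)\,\Theta_S(\bar p)\theta_S .$$
Then $J_{m_0}(\s(t)f_s^{m_0})=\phi_{m_0}(t)$.

The characters $\psi_{m_0}$ of $U(F_S)$, for $m_0\in\mathcal M$, are distinct. So there is $\eta_{m_0}\in C_c^\infty(U(F_S))$ whose integral is $1$ against $\psi_{m_0}$ and $0$ against the others. Put
$$f_{S,s}=\sum_{m_0\in\mathcal M}\int_{U(F_S)}\eta_{m_0}(u)\,uf_s^{m_0}\,du .$$
Since $T_{m_0}$ preserves $\psi_{m_0}$, we have $J_{m_0}(\s(t)f_{S,s})=\phi_{m_0}(t)$ for all $m_0$ at once.

The element $g_m$ is central in $\wt M(F_S)$ and acts trivially on $\Theta_S$. It commutes with $\varrho$, so conjugation by it preserves $\s$. Moving it to the left in the integral gives
$$J_m(\s(t)g_mf_{S,s})=|\lambda^n|_S^{\,1-n^2}\,|\lambda^n|_S^{\,n^2/2+n\sigma}\,\phi_{m_0}(t)=\delta_U(g_m)^{1/2}|m/m_0|_S^{s/2}\phi_{m_0}(t).$$
Take $f_s=f_{S,s}\otimes\bigotimes_{v\notin S}f_{0,v}$. Now apply Proposition \ref{P:unf}, noting that $\gamma z(t)=\s(\gamma t^n)$ by Lemma \ref{L:sec}.
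\end{proof}

Define
$$\Sel^S(m)=\{\gamma\in T(F)/T(F)^n:\ \gamma\in T(O_v)T(F_v)^n\text{ for all }v\notin S\}.$$
Since $n$ is odd, $T(F)/T(F)^n$ is the part $(E^\times/E^{\times n})^-$ on which ${\rm Gal}(E/F)$ acts by $-1$. The condition at $v$ says that $E(\gamma^{1/n})/E$ is unramified above $v$. In particular $\Sel^S(m)$ is finite.

For a character $\tau$ of the compact group $[T]=T(F)\backslash T(\A)$, put
$$\Pi(s,\tau)=\int_{[T]}\EE_m(z(t)g_m,f_s)\,\tau(t)^{-1}dt .$$
This is meromorphic, and holomorphic wherever $\EE$ is. Let $\tau_E(x)=\tau(x/\bar x)$. It is a unitary Hecke character of $E$, and by Hilbert's Theorem 90 it is trivial only if $\tau$ is.

The group $T(F)$ has no $n$-torsion, because $\mu_n\subset F$ and $n$ is odd. So Proposition \ref{P:eps} unfolds $\Pi(s,\tau)$ to a sum over $T(F)/T(F)^n$ of integrals over $T(\A)$. By Theorem \ref{T:loc}, only $\gamma\in\Sel^S(m)$ contribute, and the result is zero unless $\tau$ is trivial on $T(O_v)$ for all $v\notin S$. For such $\tau$, in each of the three local cases,
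$$\sum_{t\in T(F_v)/T(O_v)}\tau(t)^{-1}q_v^{-s\ell(t)}=\frac{L_v(s,\tau_E)}{\zeta_v(2s)} .$$
Choose $t_\gamma\in T(\A^S)$ with $\gamma\in t_\gamma^n\prod_{v\notin S}T(O_v)$ outside $S$. We obtain
\begin{equation}\label{period}
\begin{aligned}
\Pi(s,\tau)={}&\delta_U(g_m)^{1/2}|m/m_0|_S^{s/2}\sum_{\gamma\in\Sel^S(m)}\tau(t_\gamma)\int_{T(F_S)}\phi_{m_0}(\gamma t^n)\tau(t)^{-1}dt\\
&\times\frac{L^S(s,\tau_E)}{\prod_{j=0}^k\zeta_F^S(2s+2j)}\ \prod_{v\notin S,\ v\mid m}\frac{1+\kappa_v\tau_v(-1)q_v^{-s}}{1+\tau_v(-1)q_v^{-s}} .
\end{aligned}
\end{equation}

\subsection{The ramified constant}

\begin{prop}\label{P:kappa}
The constant $\kappa$ of Theorem \ref{T:loc} always equals $1$.
\end{prop}
\begin{proof}
Fix $v\notin S$ over the prime $p$, and a square class of uniformizers of $F_v$. By weak approximation, and since $O_S$ is principal, this class contains a squarefree $m\in O_S$ that is a unit at the other places over $p$. Choose $\phi_{m_0}\geq0$ with $\phi_{m_0}(1)>0$. Consider the points
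$$s_i=(2i+1)\pi\sqrt{-1}/\log q_v,\qquad i\in\Z,$$
at which $q_v^{-s}=-1$. Call a subset of $\C$ \emph{thin} if it is a finite union of arithmetic progressions, each with common difference in $\pi\sqrt{-1}\,\Q/\log p'$ for some prime $p'\neq p$. A thin set contains only finitely many $s_i$.

We first show that $\EE$ is holomorphic at all but finitely many $s_i$. Its cuspidal support is on the Borel subgroup, so it suffices to show this for its constant term \cite[I.4.10]{MW95}. That term is a sum of intertwining operators on $I(\nu_s)$. They involve only the roots $\epsilon_a$ and $\epsilon_a+\epsilon_b$, for which $\langle\nu_s,\alpha^\vee\rangle\in2s+\Z$.

By \eqref{GK}, the places outside $S$ contribute ratios $\zeta_F^S(2s+j)/\zeta_F^S(2s+j+1)$ with $j\in\Z$. A Dedekind zeta function has neither zeros nor poles at non-real points with integral real part, by nonvanishing on ${\rm Re}(s)\geq1$ and the functional equation. The omitted Euler factors have their singularities in a thin set. The local operators at finite places $w\in S$ are rational in $q_w^{-\sigma}$, so their poles also lie in a thin set. At the complex places the poles are real. This proves the assertion.

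Hence $\Pi(s,1)$ is holomorphic at almost all $s_i$. Now examine \eqref{period} with $\tau=1$. The sum over $\gamma$ is a positive constant. The product $\prod_j\zeta_F^S(2s+2j)$ is finite at each $s_i$. At almost all $s_i$, the function $\zeta_E^S(s)$ is nonzero, for the reason just given. So are the factors at the places $w\mid m$ other than $v$, whose zeros form a thin set.

Therefore $(1+\kappa_vq_v^{-s})/(1+q_v^{-s})$ is holomorphic at some $s_i$. This forces $\kappa_v=1$.
\end{proof}

This completes the proof of Theorem \ref{T:M2}. It also shows that the last product in \eqref{period} equals $1$.

\subsection{The residue}

\begin{thm}\label{T:gen}
For each $m_0\in\mathcal M$, let $c_{m_0}$ be any function on the finite group $T_{m_0}(F_S)/T_{m_0}(F_S)^n$. There is a section $f_s$, spherical outside $S$, such that $\Phi={\rm Res}_{s=1}\,\EE(\cdot,f_s)$ satisfies
$$\Phi_m(g_m)=\delta_U(g_m)^{1/2}\sum_{\gamma\in\Sel^S(m)}c_{m_0}(\gamma)$$
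for every squarefree $m\in O_S$ which is not a square.
\end{thm}
\begin{proof}
The $n$-th power map on $T_{m_0}(F_S)$ has finite kernel and open image. So we can choose $\phi_{m_0}$ with $\int\phi_{m_0}(\gamma t^n)\,dt=c_{m_0}(\gamma)$ for all $\gamma\in T_{m_0}(F_S)$. Let $f_s$ be given by Proposition \ref{P:eps}.

For $\tau\neq1$ the function $L^S(s,\tau_E)$ is holomorphic at $s=1$, and hence so is $\Pi(s,\tau)$. Thus the continuous function $t\mapsto\Phi_m(z(t)g_m)$ on $[T]$ has no nontrivial Fourier coefficient. It is therefore constant, and
$$\Phi_m(g_m)=\vol([T])^{-1}\,{\rm Res}_{s=1}\Pi(s,1).$$

Let $\chi_E$ be the quadratic character of $E/F$, so that $\zeta_E^S(s)=\zeta_F^S(s)L^S(s,\chi_E)$. We have $[T]=E^\times\A_F^\times\backslash\A_E^\times$, and the relative discriminant of $E$ outside $S$ is $mO_S$. Tate's volume formula for $E$ and $F$ gives, with our measures,
$$\vol([T])=C(m_0)\,|m|_S^{1/2}\,L^S(1,\chi_E),$$
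where $C(m_0)>0$ depends only on $m_0$. The factors $|m|_S^{1/2}$ and $L^S(1,\chi_E)$ cancel against those in the residue of \eqref{period}. We get
$$\Phi_m(g_m)=C'(m_0)\,\delta_U(g_m)^{1/2}\sum_{\gamma\in\Sel^S(m)}c_{m_0}(\gamma),$$
with $C'(m_0)>0$ independent of the functions $\phi_{m_0}$. It remains to divide each $\phi_{m_0}$ by $C'(m_0)$.
\end{proof}

\begin{cor}\label{C:class}
Theorem \ref{T:M1} holds.
\end{cor}
\begin{proof}
Let $c_{m_0}$ be the characteristic function of the set of $\gamma$ whose $n$-th roots generate an unramified extension of each factor of $F_S[\sqrt{m_0}]$. The sum in Theorem \ref{T:gen} then counts the classes $\gamma\in(E^\times/E^{\times n})^-$ for which $E(\gamma^{1/n})/E$ is everywhere unramified.

The group ${\rm Gal}(E/F)$ acts trivially on $\mu_n$. By Kummer theory and class field theory, these classes therefore form the group ${\rm Hom}(\Cl(E),\mu_n)^-$, of order $|\Cl(E)[n]^-|$. Since $n$ is odd, $\Cl(E)[n]^+\simeq\Cl(F)[n]$, and the result follows.
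\end{proof}

\section{Some remarks}\label{S:rmk}

If $n$ is prime, the lines in $\Sel^S(m)$ correspond to the dihedral extensions of $F$ of degree $2n$ that contain $E$ and are unramified over $E$ outside $S$. Theorem \ref{T:gen} thus realizes the count of these extensions, with arbitrary local conditions at $S$, through Fourier coefficients. For $n=3$, counts of this kind are classically packaged by Shintani's zeta function of binary cubic forms \cite{Shi}. The construction here uses no parametrization of the extensions, which is why it is uniform in $n$.

Quadratic fields over $\Q$ are also visible. Let $n$ be prime and $F=\Q(\mu_n)$, and let $d\in\Q^\times$ be a non-square in $F$. Then $\Cl(\Q(\sqrt d))[n]$ is a direct summand of $\Cl(F(\sqrt d))[n]^-$. For $n=3$, the normalized coefficient attached to $F(\sqrt d)$ is
$$|\Cl(\Q(\sqrt d))[3]|\cdot|\Cl(\Q(\sqrt{-3d}))[3]| .$$

The factor $\delta_U(g_m)^{1/2}$ is the usual unitary normalization. So the conjecture $|\Cl(E)[n]|\ll_\varepsilon|{\rm disc}\,E|^\varepsilon$ for quadratic extensions of $F$ is exactly a bound of Ramanujan type for the coefficients of $\Phi$, and the first Cohen--Lenstra moment is their mean value. We do not obtain new estimates for either problem.

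Finally, the oddness of $n$ is used for the homomorphism $z$ and the section $\s$. Lemma \ref{L:sec} is what prevents roots of unity from entering the sum over $\Sel^S(m)$. For even $n$ we expect a sum with signs, which we have not computed. Nor does our argument determine the Fourier coefficients of Kubota's theta functions, since $\Phi$ is a different residue.

\end{document}
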